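\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inter}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Roughly transitive graphs and bi-Lipschitz homogeneous
geodesic spaces with no homogeneous model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is roughly transitive if any vertex can be sent to any other by a
quasi-isometry with fixed constants. We construct roughly transitive graphs that are
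not quasi-isometric to any metric space with a transitive isometry group, which
answers a question of Benjamini. The graphs have polynomial growth, and the degree can
be any real number larger than two. They are nets in Ahlfors regular geodesic spaces
that are uniformly bi-Lipschitz homogeneous and support a Poincar\'e inequality, but
are nowhere manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

A metric space is called \emph{homogeneous} if its isometries act transitively.
Homogeneous spaces of moderate growth are very rigid. By the theorems of
Gromov~\cite{Gromov} and Trofimov~\cite{Trofimov}, a vertex-transitive graph of
polynomial growth is quasi-isometric to a nilpotent group, and so its degree of growth
is an integer. By the work of Montgomery and Zippin~\cite{MZ} and
Berestovskii~\cite{Ber}, a homogeneous geodesic space that is locally compact and
finite-dimensional is a sub-Finsler manifold. Le Donne~\cite{LDCarnot} showed that the
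self-similar ones among these spaces are the Carnot groups.

Homogeneity is lost under quasi-isometries and under bi-Lipschitz changes of the
metric, and this leads to two weaker notions. A graph is \emph{$C$-roughly transitive}
if for any two vertices $u,v$ some $C$-quasi-isometry of the graph sends $u$ to $v$.
A metric space is \emph{uniformly bi-Lipschitz homogeneous} if there is $L$ such that
for any two points $x,y$ some $L$-bi-Lipschitz homeomorphism of the space sends $x$ to
$y$. Benjamini~\cite{Benjamini} asked whether there is an infinite roughly transitive
graph that is not quasi-isometric to any homogeneous space. In this paper we construct
such graphs.

Roughly transitive graphs were studied by Elek and Tardos~\cite{ET} and by Benjamini,
Finucane and Tessera~\cite{BFT}. It is proved in~\cite{BFT} that finite
vertex-transitive graphs of bounded degree, whose size is polynomial in the diameter,
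have only tori as scaling limits. For roughly transitive graphs it is proved there
that the limit is a circle if the size is $o(\diam^\delta)$ with $\delta>1$ close to
$1$. Eskin, Fisher and Whyte~\cite{EFW} showed that there are vertex-transitive graphs
that are not quasi-isometric to Cayley graphs, but these graphs are themselves
homogeneous. Bi-Lipschitz homogeneous geodesic manifolds were studied by Le
Donne~\cite{LDsmooth,LDsurf}. Hohti~\cite{Hohti} found Lipschitz homogeneous metrics
on the Hilbert cube, which is infinite-dimensional. To our knowledge, no complete,
doubling, geodesic and bi-Lipschitz homogeneous space other than a manifold was known.

Our approach has a parallel in sphericalization, as developed by Balogh and
Buckley~\cite{BB} and by Korte, Rogovin, Shanmugalingam and Takala~\cite{KRST}. There
an unbounded space is shrunk by a radial density $\rho:(0,\infty)\to(0,\infty)$, so
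that infinity becomes a point. The density is an integrable Borel function subject to
two conditions.
\begin{itemize}
\item[\textbf{(A)}] For some $C_A$ we have $\rho(r)\le C_A\rho(s)$ for all $r,s>0$
with $r\le 2s+1$ and $s\le 2r+1$.
\item[\textbf{(B)}] For some $C_B$ we have
$\int_r^\infty\rho(t)\,dt\le C_B(r+1)\rho(r)$ for all $r>0$.
\end{itemize}
By (A) each annulus is merely rescaled, up to a bounded factor, and by (B) all later
annuli together are comparable in size to the current one. The geometry at the new
point is therefore decided one annulus at a time, and distortions in different annuli
do not accumulate.

A similar picture appears
at every point of our space. Each point will be the end of a chain of annular shells.
Any two such chains can be matched shell by shell with bounded distortion, and this
gives a bi-Lipschitz map between their ends. Conditions (A) and (B) also give the
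growth rates that the construction realizes.

\begin{thm}\label{thm-graph}
Let $\rho$ satisfy \textup{(A)} and \textup{(B)}. Then there is an infinite connected
graph $G$ of bounded degree with the following properties.
\begin{itemize}
\item[\textup{(a)}] $G$ is roughly transitive.
\item[\textup{(b)}] The number of vertices in any ball of radius $r\ge1$ is comparable
to $r/\rho(r)$.
\item[\textup{(c)}] $G$ is not quasi-isometric to any homogeneous metric space.
\end{itemize}
\end{thm}

The homogeneous space in (c) is not assumed to be geodesic or locally compact. The
density $\rho(t)=(t+2)^{1-\alpha}(\log(t+2))^{-\beta}$, with $\alpha>2$ and
$\beta\in\R$, gives growth of order $r^\alpha(\log r)^\beta$. The graphs are nets in
geodesic spaces, for which we prove the following.

\begin{thm}\label{thm-space}
For every real $\alpha>2$ there is a proper geodesic metric space $X$, which can be
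taken either compact or unbounded, with the following properties.
\begin{itemize}
\item[\textup{(a)}] $X$ is uniformly bi-Lipschitz homogeneous.
\item[\textup{(b)}] $X$ is Ahlfors $\alpha$-regular.
\item[\textup{(c)}] $X$ supports a $1$-Poincar\'e inequality.
\item[\textup{(d)}] No nonempty open subset of $X$ is a manifold, and $X$ is not
homeomorphic to any homogeneous metric space.
\end{itemize}
If $\alpha=2+\log m/\log b$ with integers $m\ge2$ and $b\in\{8,12,16,\dots\}$, then
the unbounded space can be chosen to have a surjective similarity of ratio $b$.
\end{thm}

Thus the metric characterization of Carnot groups has no bi-Lipschitz version. The
compact spaces show that the torus theorem of~\cite{BFT} has no rough version either.

\begin{cor}\label{cor-finite}
For every $\alpha>2$ there are a constant $C$ and finite $C$-roughly transitive graphs
$G_n$ of uniformly bounded degree, with $\diam G_n\simeq n$ and $\#G_n\simeq n^\alpha$,
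such that no subsequence of the graphs, rescaled to unit diameter, converges to a
manifold in the Gromov--Hausdorff sense.
\end{cor}

Our method gives nothing for exponents below $2$. It does not decide whether a
bi-Lipschitz homogeneous geodesic \emph{surface} is locally bi-Lipschitz to the plane,
see~\cite{LDsurf}. Nor does it decide the conjecture of Freeman and Le Donne~\cite{FLD},
which assumes in addition that the space has a quasi-inversion.

The space $X$ is an inverse limit of branched covers of the plane or of a torus.
Related inverse limits were used by Laakso~\cite{Laakso}, Cheeger and
Kleiner~\cite{CK}, and Kleiner and Schioppa~\cite{KS}. We branch in the same way at
every new point of a sequence of finer and finer square grids. A piecewise affine map
with integer coefficients preserves all these grids at once. If it is supported in a
disc, it lifts to the limit with no increase in its Lipschitz constant. Piecewise
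integral twists are known from another context, see Panti~\cite{Panti}, and proving
homogeneity by a limit of smaller and smaller corrections is classical in topology,
see Anderson~\cite{Anderson}.

Section~\ref{sect-prelim} converts a density into a sequence of scales and defines
$X$. Section~\ref{sect-homog} contains the main argument, the proof of bi-Lipschitz
homogeneity. We estimate the measure of balls in Section~\ref{sect-measure} and prove
the Poincar\'e inequality in Section~\ref{sect-PI}. In Section~\ref{sect-models} we
rule out homogeneous models and pass to graphs.

\section{Preliminaries}\label{sect-prelim}

\subsection{Standing assumptions}

We fix integers $m\ge2$ and $b\ge8$ and treat two cases together.
\begin{itemize}
\item In the \emph{planar case}, $P=\R^2$ and $I=\Z$.
\item In the \emph{toral case}, $P=\R^2/4m\Z^2$ and $I=\{0,1,2,\dots\}$.
\end{itemize}
We also fix positive numbers $r_k$, $k\in I$, such that
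\begin{equation}\label{eq-scales}
r_0=1,\qquad \frac{r_k}{r_{k+1}}\in4\Z,\qquad 8\le\frac{r_k}{r_{k+1}}\le b .
\end{equation}
The constants in $\lesssim$ and $\simeq$ depend only on $m$ and $b$, and on $\rho$ or
$\alpha$ when these are present. The length of a curve $\gamma$ is $\ell(\gamma)$.

A map $f:(Y,d)\to(Y',d')$ is a \emph{$C$-quasi-isometry} if every point of $Y'$ is
within distance $C$ of $f(Y)$ and
\[
C^{-1}d(x,y)-C\le d'(f(x),f(y))\le Cd(x,y)+C\quad\text{for all }x,y\in Y .
\]

\subsection{The scales associated with a density}

In a sphericalization, a point at distance $t\ge1$ from the base point ends up at
distance about $t\rho(t)$ from the new point, see~\cite[Lemma 3.12]{KRST}. We choose
the scales at which this quantity drops by the factor $m$.

\begin{lem}\label{lem-scales}
Let $\rho$ satisfy \textup{(A)} and \textup{(B)}. Then there are $m$, $b$ and
$(r_k)_{k\in\Z}$ as in~\eqref{eq-scales} such that
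\[
m^{-k}r_k^2\simeq r_k/\rho(r_k)\quad\text{for all }k\le0 .
\]
\end{lem}

\begin{proof}
By~\cite[Lemma 2.2]{KRST}, with $\eps=1/(C_AC_B)$,
\[
(s+1)^{1+\eps}\rho(s)\le C_AC_B(r+1)^{1+\eps}\rho(r)\quad\text{for }0<r\le s .
\]
Put $h(t)=t\rho(t)/\rho(1)$. This inequality and iteration of (A) give $C,q\ge1$,
depending only on $C_A$ and $C_B$, such that
\begin{equation}\label{eq-h}
C^{-1}(r/s)^q\le h(s)/h(r)\le C(r/s)^\eps\quad\text{for }1\le r\le s .
\end{equation}
Let $c=C^{-1}2^{-q}$ and fix an integer $m\ge 8^qC/c$. For $i\ge0$ let $R_i$ be the
least number in $\{1,2,4,\dots\}$ with $h(R_i)\le m^{-i}$. Then $R_0=1$ and
$R_i\le R_{i+1}$. Minimality and~\eqref{eq-h} give $h(R_i)\ge cm^{-i}$, and so
\[
\frac cm\le\frac{h(R_{i+1})}{h(R_i)}\le\frac1{cm}.
\]
By~\eqref{eq-h} again, $8\le R_{i+1}/R_i\le(Cm/c)^{1/\eps}$. These ratios are powers
of two. We take $r_{-i}=R_i$ for $i\ge0$ and $r_k=8^{-k}$ for $k>0$.
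\end{proof}

\begin{remark}\label{rem-alpha}
Given $\alpha>2$, choose $m$ so that $\lambda=m^{1/(\alpha-2)}\ge8$, and put
$r_k=2^{-\lfloor k\log_2\lambda\rfloor}$. Then~\eqref{eq-scales} holds with any
$b\ge2\lambda$, and $m^{-k}r_k^2\simeq r_k^\alpha$ for all $k$. If
$\alpha=2+\log m/\log b$ as in Theorem~\ref{thm-space}, we take $r_k=b^{-k}$ instead.
\end{remark}

\subsection{The space \texorpdfstring{$X$}{X} and its metric}

Let $\Lambda_k$ be the image of $r_k\Z^2$ in $P$, and put
\[
N_*=\bigcap_{k\in I}\Lambda_k,\qquad
N_j=\Lambda_j\setminus\Lambda_{j-1}\quad\text{when }j-1\in I .
\]
These sets are pairwise disjoint. We have $N_*=\{0\}$ in the planar case and
$N_*=\Lambda_0$ in the toral case. For each index $j$, including $*$, fix a
homomorphism
\[
\omega_j:H_1(P\setminus N_j;\Z)\to\Z/m\Z
\]
that takes the value $1$ on every small positively oriented circle around a point of
$N_j$. In the plane $\omega_j$ is the sum of the winding numbers modulo $m$. On the
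torus it exists because $m$ divides $\#N_j$. Let $C_j\to P$ be the $m$-fold cyclic
branched cover defined by $\omega_j$. Each point of $N_j$ has exactly one preimage
in~$C_j$.

For $k\in I$, the family $(\omega_*,(\omega_j)_{j\le k})$ maps
$H_1(P\setminus\Lambda_k;\Z)$ onto a direct sum of copies of $\Z/m\Z$. Let
$p_k:S_k\to P$ be the associated connected branched cover. A small circle around a
point of $\Lambda_k$ is sent to an element of order $m$. Hence $S_k$ is an oriented
surface tiled by squares of side $r_k$, with exactly $4m$ squares around each vertex.
Let $V_k=p_k^{-1}(\Lambda_k)$ be the set of vertices, and let $d_k$ be the piecewise
Euclidean length metric of $S_k$. It is proper.

Since $\Lambda_k\cap N_{k+1}=\emptyset$, we can identify $S_{k+1}$ with the fibre
product $S_k\times_PC_{k+1}$. The projection $S_{k+1}\to S_k$ is an $m$-fold branched
cover, and each point of $p_k^{-1}(N_{k+1})$ has exactly one preimage.

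\begin{deff}
Let $X$ be the inverse limit of the surfaces $S_k$, with projections
$\pi_k:X\to S_k$, and let
\[
d(x,y)=\sup_{k\in I}d_k(\pi_kx,\pi_ky).
\]
\end{deff}

For each $k$ we can also write
\begin{equation}\label{eq-product}
X=\Big\{(z,(z_j)_{j>k})\in S_k\times\prod_{j>k}C_j:
\text{ each $z_j$ lies over }p_k(z)\Big\}.
\end{equation}

\begin{lem}\label{lem-metric}
For all $x,y\in X$ and $k\in I$,
\begin{equation}\label{eq-dk}
d_k(\pi_kx,\pi_ky)\le d(x,y)\le d_k(\pi_kx,\pi_ky)+r_k/2 .
\end{equation}
The space $(X,d)$ is proper and geodesic, and every curve $\gamma$ in $X$ satisfies
\begin{equation}\label{eq-length}
\ell(\gamma)=\ell(\pi_k\circ\gamma)=\ell(p_k\circ\pi_k\circ\gamma).
\end{equation}
\end{lem}

\begin{proof}
Write $\delta_k=d_k(\pi_kx,\pi_ky)$. The projections are $1$-Lipschitz, so
$\delta_k\le\delta_{k+1}$. There is a point $a\in p_k^{-1}(N_{k+1})$ within distance
$\sqrt2\,r_{k+1}$ of $\pi_kx$. Lift geodesics from $\pi_kx$ to $a$ and from $\pi_ky$
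to $a$, starting at $\pi_{k+1}x$ and $\pi_{k+1}y$. The lifts end at the only preimage
of $a$, and so $\delta_{k+1}\le\delta_k+3r_{k+1}$. As
$3\sum_{j>k}r_j\le 3r_k/7$, we get~\eqref{eq-dk}.

It follows that $d$ is a finite metric that induces the inverse limit topology. The
maps $\pi_k$ are proper and surjective, so $X$ is proper. If $\pi_kz$ is a midpoint of
$\pi_kx$ and $\pi_ky$, then $d(x,z)$ and $d(z,y)$ are at most $(d(x,y)+r_k)/2$. By
compactness $X$ has midpoints, and hence it is geodesic.

The map $p_k$ is a local isometry off the discrete set $V_k$, and near a vertex it
preserves the distance to that vertex. Thus it preserves lengths of curves, and
$\ell(\pi_k\circ\gamma)$ does not depend on $k$. Since $d$ is the increasing limit of
the $d_k$, we have $\ell(\gamma)=\sup_k\ell(\pi_k\circ\gamma)$.
\end{proof}

In particular $X$ is unbounded in the planar case and compact in the toral case.

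\begin{remark}\label{rem-similar}
In the planar case with $r_k=b^{-k}$, the dilation $z\mapsto bz$ maps $N_{j+1}$ onto
$N_j$ and fixes $N_*$. It therefore lifts to homeomorphisms $S_1\to S_0$ and
$C_{j+1}\to C_j$. By~\eqref{eq-product} these define a homeomorphism of $X$.
By~\eqref{eq-length} it multiplies all lengths, and hence all distances, by $b$.
\end{remark}

\section{Bi-Lipschitz homogeneity}\label{sect-homog}

In this section we prove Theorem~\ref{thm-space}(a). Subsection~\ref{subs-ends}
reduces the problem to a single shell. In Subsection~\ref{subs-moves} we construct a
map that exchanges neighbourhoods of two vertices, and in Subsection~\ref{subs-match}
we combine boundedly many such maps in each shell.

We use the following neighbourhoods. The \emph{sup-distance} on $S_k$ is the length
metric given by the maximum norm in each square. For $v\in V_k$ and $0<t<1$ let
$D(v,t)$ be the set of points at sup-distance at most $tr_k$ from $v$. It is a closed
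disc made of $4m$ squares of side $tr_k$, which we call its \emph{quadrants}. Put
\[
K(v)=\pi_k^{-1}\big(D(v,\tfrac12)\big),\qquad
U(v)=\pi_k^{-1}\big(\inter D(v,\tfrac34)\big).
\]
For each $k$ the sets $K(v)$, $v\in V_k$, cover $X$. The set $U(v)$ is open, and
$\diam U(v)\le3r_k$ by~\eqref{eq-dk}.

\subsection{Gluing maps along an end}\label{subs-ends}

\begin{lem}\label{lem-glue}
Let $U_0\supset U_1\supset\cdots$ be open subsets of $X$ with $\diam U_i\to0$. For each
$i\ge0$ let $g_i$ be an $L$-bi-Lipschitz homeomorphism of $X$ such that
\begin{itemize}
\item[\textup{(i)}] $g_i$ is the identity outside a compact subset of $U_i$,
\item[\textup{(ii)}] $g_i$ preserves the length of every curve in $U_{i+1}$.
\end{itemize}
Then the maps $f_n=g_0\circ\cdots\circ g_n$ converge uniformly to an $L$-bi-Lipschitz
homeomorphism of $X$.
\end{lem}

\begin{proof}
By (i) we have $g_i(U_i)=U_i$. Fix $n$ and $z\in X$. If $z\notin U_0$, then $f_n$ is
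the identity near $z$. Otherwise let $i\le n$ be the largest index with $z\in U_i$.
The maps $g_{i+1},\dots,g_n$ are the identity on a neighbourhood $W\subset U_i$ of
$z$. The map $g_i$ takes $W$ into $U_i$ and changes lengths by a factor at most $L$.
Next, $g_{i-1}$ preserves lengths in $U_i$ and takes $U_i$ into $U_{i-1}$, where
$g_{i-2}$ preserves lengths, and so on. Thus
\[
L^{-1}\ell(\gamma)\le\ell(f_n\circ\gamma)\le L\,\ell(\gamma)
\]
for curves $\gamma$ in $W$. By subdivision this holds for all curves. Since $X$ is
geodesic, the homeomorphism $f_n$ is $L$-bi-Lipschitz.

For $n'>n$, the map $g_{n+1}\circ\cdots\circ g_{n'}$ and its inverse move points by at
most $\diam U_{n+1}$. Hence $(f_n)$ and $(f_n^{-1})$ converge uniformly. Their limits
are $L$-Lipschitz and inverse to each other.
\end{proof}

\begin{remark}
There is an analogy with sphericalization here. If the shells
$U_i\setminus U_{i+1}$ are magnified so that their sizes grow geometrically, the point
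at their centre recedes to infinity, and sphericalizing brings it back.
By~\cite[Lemmas 3.11 and 3.12]{KRST}, a sphericalized metric is determined up to a
constant by what happens on single annuli. Lemma~\ref{lem-glue} is the corresponding
statement for maps.
\end{remark}

\subsection{Exchanging two vertices}\label{subs-moves}

We first give a criterion for lifting a map of $S_k$ to $X$.

\begin{lem}\label{lem-lift}
Let $E\subset S_k$ be a closed disc, and let $\phi$ be a homeomorphism of $S_k$ that is
the identity outside a compact subset of $\inter E$. Suppose that $\phi$ maps
$p_k^{-1}(\Lambda_j)$ onto itself for every $j\ge k$. Then there is a homeomorphism
$g$ of $X$ with $\pi_k\circ g=\phi\circ\pi_k$ that is the identity outside
$\pi_k^{-1}(E)$.
\end{lem}

\begin{proof}
Fix $j>k$. The discrete set $M=p_k^{-1}(N_j)$ is preserved by $\phi$. Choose a closed
disc $E'\subset E$ whose interior contains the support of $\phi$ and whose boundary
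misses $M$. Over $E'\setminus M$, the cover $S_k\times_PC_j\to S_k$ is a principal
$\Z/m\Z$-bundle. Its monodromy is $1$ around every puncture, because $p_k$ is an
orientation-preserving local homeomorphism at the points of $M$.

The classes of the small positive circles around the punctures generate
$H_1(E'\setminus M;\Z)$. The map $\phi$ preserves orientation, so it permutes these
classes and preserves the monodromy. Hence it lifts to an equivariant homeomorphism of
the bundle. Over the connected set $\partial E'$ this lift acts as one deck
transformation, which we may arrange to be the identity. Extend the lift by the
identity outside $E'$ and by continuity over $M$.

We obtain a homeomorphism of $S_k\times_PC_j$ that covers $\phi$, for each $j>k$.
By~\eqref{eq-product} these homeomorphisms together define $g$.
\end{proof}

A \emph{domino} in $S_k$ is the union of two squares with a common edge. It projects
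homeomorphically onto a rectangle with sides $2r_k$ and $r_k$. We say that
$v,w\in V_k$ are a \emph{knight's move} apart if they are diagonally opposite corners
of a domino.

\begin{prop}\label{prop-knight}
There is $L_0=L_0(m)$ with the following property. Let $v,w\in V_k$ be diagonally
opposite corners of a domino $H$. Then there is an $L_0$-bi-Lipschitz homeomorphism
$g$ of $X$ such that
\begin{itemize}
\item[\textup{(i)}] $g(K(v))=K(w)$ and $g(U(v))=U(w)$,
\item[\textup{(ii)}] $g$ preserves the length of every curve in $U(v)$,
\item[\textup{(iii)}] $g(x)=x$ if the sup-distance from $\pi_kx$ to $H$ is at least
$r_k$.
\end{itemize}
\end{prop}

\begin{proof}
We rescale so that $r_k=1$, and choose coordinates in $P$ in which $H$ lies over
$[0,2]\times[0,1]$, with $v$ over $(0,0)$ and $w$ over $(2,1)$. By the
\emph{$\eta$-grid} we mean the set of points of $S_k$ over $\eta\Z^2$.

\emph{Step 1: a symmetric disc.} Let $R$ be the part of $H$ over
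$[\frac34,\frac54]\times[\frac14,\frac34]$, and put
\[
\Delta=D(v,\tfrac34)\cup R\cup D(w,\tfrac34).
\]
The two discs lie over the disjoint squares $[-\frac34,\frac34]^2$ and
$[\frac54,\frac{11}4]\times[\frac14,\frac74]$. Each of them meets $R$ exactly in one
vertical side of $R$. Thus $\Delta$ is a closed disc made of squares of the
$\frac14$-grid. The only vertices of $S_k$ in $\Delta$ are the interior points $v$ and
$w$.

The half-turn of $H$ about its centre preserves $R$ and takes one quadrant of
$D(v,\frac34)$ onto one quadrant of $D(w,\frac34)$. Both discs have $4m$ quadrants.
So the half-turn extends to an orientation-preserving involution $\tau$ of $\Delta$
that exchanges $v$ and $w$ and permutes the squares of the $\frac14$-grid in $\Delta$
isometrically. Let $\ell_0$ be the length of $\partial\Delta$. On $\partial\Delta$ the
map $\tau$ is a nontrivial involution that preserves length and orientation, so it is
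the shift by $\ell_0/2$. It preserves the $\frac14$-grid, whence
$\ell_0/2\in\frac14\Z$.

\emph{Step 2: coordinates in a collar.} Let $c_0,c_1,\dots,c_N=c_0$ be the corners of
the polygon $\partial\Delta$ in cyclic order, and let $a_i\in\frac14\Z$ be the length
of the side from $c_{i-1}$ to $c_i$. Put $\eps_i=1$ if the interior angle at $c_i$ is
$\pi/2$, and $\eps_i=-1$ if it is $3\pi/2$. For $0<t\le\frac1{10}$, the points at
sup-distance $t$ from $\Delta$ form a parallel polygon, with sides of length
$a_i+(\eps_{i-1}+\eps_i)t$. Denote its total length by $\ell_t$. Since $\frac1{10}$ is
less than half the mesh of the grid, these polygons and $\partial\Delta$ fill an
embedded annulus, which contains no vertex of $S_k$. Let $E$ be the closed disc formed
by $\Delta$ and this annulus.

We give a point of the annulus the coordinates $(t,\theta)$, where
$\theta\in\R/\ell_t\Z$ is arc length along the polygon through the point, measured
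from the corner that corresponds to $c_0$. In the trapezoid along the $i$th side take
Cartesian coordinates $(\xi,t)$ with origin $c_{i-1}$. There
\begin{equation}\label{eq-theta}
\theta=\xi+\eps_{i-1}t+\sum_{l<i}\big(a_l+(\eps_{l-1}+\eps_l)t\big).
\end{equation}
Let $\eta=1/(4n)$ with $n$ a positive integer. If $t\in\eta\Z$, then
$\ell_t\in\eta\Z$. By~\eqref{eq-theta}, a point of the annulus belongs to the
$\eta$-grid if and only if $t$ and $\theta$ both lie in $\eta\Z$.

\emph{Step 3: the twist.} Let $\phi=\tau$ on $\Delta$, let
\[
\phi(t,\theta)=\big(t,\ \theta+\tfrac12\ell_0-8\ell_0t\big)
\quad\text{for }0\le t\le\tfrac1{16},
\]
and let $\phi$ be the identity elsewhere. The definitions agree at $t=0$ and at
$t=\frac1{16}$. By~\eqref{eq-theta}, $\phi$ is a piecewise affine homeomorphism with
finitely many pieces in $E$. Up to isometry, $E$ and $\phi|_E$ depend only on $m$.
Hence $\phi$ changes lengths by a factor at most $L_0(m)$.

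The map $\phi$ exchanges $v$ and $w$ and fixes all other vertices, so it preserves
$p_k^{-1}(\Lambda_k)$. Since $\ell_0/2\in\frac14\Z$ and $8\ell_0\in\Z$, Step 2 shows
that $\phi$ and $\phi^{-1}$ preserve the $\eta$-grid for every $\eta=1/(4n)$.
By~\eqref{eq-scales}, these grids include $p_k^{-1}(\Lambda_j)$ for all $j>k$.

Let $g$ be the lift of $\phi$ from Lemma~\ref{lem-lift}. By~\eqref{eq-length} it
changes lengths by a factor at most $L_0$, so it is $L_0$-bi-Lipschitz. Properties (i)
and (ii) hold because $\phi=\tau$ on $D(v,\frac34)$. Property (iii) holds because $E$
lies within sup-distance $\frac34+\frac1{10}$ of $H$.
\end{proof}

\subsection{Matching the shells of two points}\label{subs-match}

\begin{lem}\label{lem-board}
Let $n\ge3$. Join two points of $\{0,\dots,n\}^2$ if they differ by $(\pm1,\pm2)$ or
$(\pm2,\pm1)$. The resulting graph is connected, and it stays connected when $(0,0)$
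is deleted.
\end{lem}

\begin{proof}
For $n=3$ the vertices split into the four cycles
\begin{align*}
&(0,0),(1,2),(3,3),(2,1); &&(0,3),(1,1),(3,0),(2,2);\\
&(0,1),(1,3),(3,2),(2,0); &&(0,2),(2,3),(3,1),(1,0).
\end{align*}
These are linked by the edges from $(1,2)$ to $(2,0)$, from $(1,2)$ to $(3,1)$, and
from $(1,1)$ to $(3,2)$. This proves both claims for $n=3$. A larger board is a union
of overlapping translates of this one.
\end{proof}

\begin{prop}\label{prop-shell}
There is $L_1=L_1(m,b)$ with the following property. Let $v\in V_k$ and
$x,y\in K(v)$. Then there are $w\in V_{k+1}$ and an $L_1$-bi-Lipschitz homeomorphism
$g$ of $X$ such that
\begin{itemize}
\item[\textup{(i)}] $y\in K(w)$, $g^{-1}(x)\in K(w)$ and $U(w)\subset U(v)$,
\item[\textup{(ii)}] $g$ is the identity outside a compact subset of $U(v)$,
\item[\textup{(iii)}] $g$ preserves the length of every curve in $U(w)$.
\end{itemize}
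\end{prop}

\begin{proof}
Divide $D=D(v,\frac12)$ into squares of side $r_{k+1}$. The grid points in each
quadrant form a board $\{0,\dots,n\}^2$, with $v$ at $(0,0)$ and
$n=r_k/(2r_{k+1})\ge4$. Let $A$ be the set of vertices of $S_{k+1}$ over $D$. Then
$\#A\le4mb^2$. The point $\pi_{k+1}y$ lies in a square of $S_{k+1}$ over $D$, and the
same is true of $\pi_{k+1}x$. Taking nearest corners, we find $w,w'\in A$ with
$y\in K(w)$ and $x\in K(w')$.

We claim that any two vertices in $A$ are joined by a chain of knight's moves whose
dominoes lie over $D$. A pair of adjacent small squares in a quadrant lifts to a domino
in $S_{k+1}$, and the lift of one corner can be prescribed. Every grid point of $D$
other than $v$ lies over $N_{k+1}$, so it has only one lift. Neighbouring quadrants
have such points in common. By Lemma~\ref{lem-board}, all vertices of $A$ that do not
lie over $v$ are therefore joined to each other. Each lift of $v$ is a knight's move
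from the lift of a point $(2,1)$. This proves the claim.

Take a chain from $w$ to $w'$ with at most $4mb^2$ moves, and let $g$ be the
composition of the corresponding maps from Proposition~\ref{prop-knight}. Then $g$ is
bi-Lipschitz with constant $L_1=L_0^{4mb^2}$. It maps $K(w)$ onto $K(w')$ and
preserves lengths in $U(w)$. Since $r_{k+1}\le r_k/8$, both $U(w)$ and the support of
$g$ lie in $\pi_k^{-1}(D(v,\frac58))$, which is a compact subset of $U(v)$.
\end{proof}

We can now prove the main result of the section.

\begin{thm}\label{thm-homog}
There is $L=L(m,b)$ such that for all $x,y\in X$ some $L$-bi-Lipschitz homeomorphism
of $X$ maps $y$ to $x$.
\end{thm}

\begin{proof}
We first reduce to the case where $x,y\in K(v)$ for some $k\in I$ and $v\in V_k$. In
the planar case this always holds. Indeed, let $o\in X$ lie over the origin. Then
$\pi_ko\in V_k$ for all $k$, and $x,y\in K(\pi_ko)$ once
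$r_k\ge2\max\{d(x,o),d(y,o)\}$. In the toral case $p_0$ maps $V_0$ bijectively onto
$\Z^2/4m\Z^2$. By Lemma~\ref{lem-board}, any two vertices of $S_0$ are joined by at
most $16m^2$ knight's moves. So the reduction follows from
Proposition~\ref{prop-knight}, at the cost of a factor $L_0^{16m^2}$.

Put $x_0=x$ and $v_0=v$. Suppose that $v_i\in V_{k+i}$ and $x_i,y\in K(v_i)$.
Proposition~\ref{prop-shell} gives a vertex $v_{i+1}\in V_{k+i+1}$ and a map $g_i$.
The points $x_{i+1}=g_i^{-1}(x_i)$ and $y$ lie in $K(v_{i+1})$, so the process
continues.

The sets $U_i=U(v_i)$ and the maps $g_i$ satisfy the hypotheses of
Lemma~\ref{lem-glue}. Hence $f_n=g_0\circ\cdots\circ g_n$ converges uniformly to an
$L_1$-bi-Lipschitz homeomorphism $f$. We have $f_n(x_{n+1})=x$ and
$d(x_{n+1},y)\le3r_{k+n+1}\to0$. Thus $f(y)=x$.
\end{proof}

\section{The doubling property of \texorpdfstring{$\mu$}{mu}}\label{sect-measure}

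We now equip $X$ with a measure and estimate the measure of balls. The cover
$S_{k+1}\to S_k$ has degree $m$, so the following prescription is consistent as $k$
varies.

\begin{deff}
Let $\mu$ be the Borel measure on $X$ such that
\[
\mu(\pi_k^{-1}(A))=m^{-k}\area(A)
\]
for all $k\in I$ and all Borel sets $A\subset S_k$.
\end{deff}

For $r>0$ let $k(r)$ be the least $k\in I$ with $r_k\le r$.

\begin{thm}\label{thm-measure}
If $x\in X$, $r>0$ and $k=k(r)$, then
\[
\mu(B(x,r))\simeq m^{-k}r_k^2 .
\]
In particular $\mu$ is doubling.
\end{thm}

\begin{proof}
Let $B_k(s)$ be the ball of radius $s$ around $\pi_kx$ in $S_k$. By~\eqref{eq-dk},
\[
\pi_k^{-1}(B_k(r_k/2))\subset B(x,r)\subset\pi_k^{-1}(B_k(r)).
\]
The ball $B_k(r_k/2)$ projects onto a Euclidean disc of the same radius, so its area
is at least $\pi r_k^2/4$. Either $r<br_k$, or we are in the toral case and $k=0$. In
both situations the number of squares that meet $B_k(r)$ is bounded in terms of $m$
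and $b$. This proves the estimate. Doubling follows because $k(r)-1\le k(2r)\le k(r)$.
\end{proof}

With the scales of Remark~\ref{rem-alpha} we obtain $\mu(B(x,r))\simeq r^\alpha$ for
$0<r<\diam X$, which is Theorem~\ref{thm-space}(b). With the scales of
Lemma~\ref{lem-scales}, Condition (A) gives
\begin{equation}\label{eq-growth}
\mu(B(x,r))\simeq r/\rho(r)\quad\text{for }x\in X\text{ and }r\ge1 .
\end{equation}

\section{On the Poincar\'e inequality}\label{sect-PI}

This section proves Theorem~\ref{thm-space}(c) and is not needed for the results on
graphs. The method of averaging over fibres follows Cheeger and Kleiner~\cite{CK}.

A Borel function $g\ge0$ is an \emph{upper gradient} of $u$ if
$|u(x)-u(y)|\le\int_\gamma g\,ds$ for every rectifiable curve $\gamma$ from $x$ to $y$.
In a complete space with a doubling measure, the $1$-Poincar\'e inequality for
Lipschitz functions and their upper gradients implies the same inequality for all
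measurable functions, see Keith~\cite[Theorem 2]{Keith}. So it suffices to prove the
following.

\begin{thm}\label{thm-PI}
Let $u$ be a Lipschitz function on $X$ with upper gradient $g$. Then for all $x\in X$
and $r>0$,
\[
\inf_{c\in\R}\int_{B(x,r)}|u-c|\,d\mu\lesssim r\int_{B(x,3r)}g\,d\mu .
\]
\end{thm}

\begin{proof}
By~\eqref{eq-product}, the compact group $\Gamma_j=\prod_{i>j}\Z/m\Z$ acts on $X$ by
deck transformations. The action preserves $d$ and $\mu$, and its orbits are the
fibres of $\pi_j$. Let $u_j$ and $g_j$ be the averages of $u$ and $g$ over $\Gamma_j$,
which we also regard as functions on $S_j$. By~\eqref{eq-dk}, $u_j\to u$ uniformly.

A line segment in $S_j$ lifts to a curve of the same length in $X$. Averaging over the
$\Gamma_j$-translates of the lift shows that $u_j$ is Lipschitz on $S_j$ and that
$|\nabla u_j|\le g_j$ almost everywhere. Let $W$ be a union of at most $N$ squares of
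$S_j$ that is connected through common edges. Chaining the Euclidean Poincar\'e
inequality over dominoes gives
\begin{equation}\label{eq-localPI}
\inf_c\int_{\pi_j^{-1}(W)}|u_j-c|\,d\mu\le C(N)\,r_j\int_{\pi_j^{-1}(W)}g\,d\mu .
\end{equation}

Let $Q$ be a square of $S_j$. Its interior contains a point with only one preimage in
$S_{j+1}$. Hence the preimage of $Q$ consists of at most $mb^2$ squares and is
connected through edges. Since $u_j$ is the average of $u_{j+1}$ over the fibres of
$S_{j+1}\to S_j$, inequality~\eqref{eq-localPI} at level $j+1$ yields
\begin{equation}\label{eq-increment}
\int_{\pi_j^{-1}(Q)}|u_{j+1}-u_j|\,d\mu
\le2\inf_c\int_{\pi_j^{-1}(Q)}|u_{j+1}-c|\,d\mu
\lesssim r_j\int_{\pi_j^{-1}(Q)}g\,d\mu .
\end{equation}

Now let $k=k(r)$, and let $W$ be the union of the squares of $S_k$ that meet the open
ball of radius $r$ around $\pi_kx$. There are boundedly many of them, they are
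connected through edges, and
\[
B(x,r)\subset\pi_k^{-1}(W)\subset B(x,3r)
\]
by~\eqref{eq-dk}. Sum~\eqref{eq-increment} over all $j\ge k$ and all squares of $S_j$
over $W$, and add~\eqref{eq-localPI} for $j=k$. As $\sum_{j\ge k}r_j\le2r$, the claim
follows.
\end{proof}

\section{Absence of homogeneous models}\label{sect-models}

It remains to show that no homogeneous space resembles $X$, either topologically or at
large scales. As in Gromov's proof of the polynomial growth theorem, we rely on the
following result.

\begin{thm}[{Montgomery and Zippin~\cite[Chapter 6]{MZ}, see also~\cite{Gromov}}]
\label{thm-MZ}
Let $Y$ be a homogeneous metric space that is locally compact, connected, locally
connected and of finite topological dimension. Then the isometry group of $Y$ is a Lie
group, and $Y$ is a manifold.
\end{thm}

A proper geodesic doubling space has all four topological properties in this
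statement, because it has finite Hausdorff dimension.

\subsection{Essential loops at all scales}

\begin{lem}\label{lem-loops}
Let $x\in X$ and $k-1\in I$. Then there are a $2r_k$-Lipschitz loop
$\gamma:\R/\Z\to B(x,5r_k)$ and a $(2/r_k)$-Lipschitz map $F:X\to\R/\Z$ such that
$F\circ\gamma$ has degree $\pm1$.
\end{lem}

\begin{proof}
Take a square of $S_{k-1}$ that contains $\pi_{k-1}x$. In its interior choose three
consecutive points $a_-,a,a_+$ of the grid of mesh $r_k$ on a horizontal line, with
$a$ within distance $3r_k$ of $\pi_{k-1}x$. Each of the three has a single lift to
$S_k$, which we denote by the same letter. Then $d_k(\pi_kx,a)\le3r_k$.

The segment $[a_-,a]$ lifts to $m$ edges joining $a_-$ to $a$, and $[a,a_+]$ lifts to
$m$ edges joining $a$ to $a_+$. Around $a$, lifts of the two kinds alternate. Let
$e_1,e_1',e_2,e_2'$ be four consecutive ones. The simple loops $\sigma=e_1\cup e_2$
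and $\sigma'=e_1'\cup e_2'$ meet only at $a$, and they cross there.

The points within distance $r_k/4$ of $\sigma'$ form an annulus with core $\sigma'$.
On this annulus let $F_0$ be $2/r_k$ times the signed distance to $\sigma'$, taken
modulo $1$. Elsewhere let $F_0=\frac12$. Then $F_0:S_k\to\R/\Z$ is
$(2/r_k)$-Lipschitz and has degree $\pm1$ on $\sigma$. Put $F=F_0\circ\pi_k$.

Parametrize $\sigma$ with constant speed $2r_k$. For each $j>k$ the loop
$p_k\circ\sigma$ passes through a point of $N_j$, and this point has only one preimage
in $C_j$. Cutting the loop there and lifting the resulting path gives a closed lift to
$C_j$. By~\eqref{eq-product} these lifts define a loop $\gamma$ in $X$ with
$\pi_k\circ\gamma=\sigma$. It is $2r_k$-Lipschitz by~\eqref{eq-length}, and it lies in
$B(x,5r_k)$ by~\eqref{eq-dk}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-space}]
Use the scales of Remark~\ref{rem-alpha}, in the planar or the toral case. Parts
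(a)--(c) follow from Theorems~\ref{thm-homog}, \ref{thm-measure} and~\ref{thm-PI}, and
the last assertion follows from Remark~\ref{rem-similar}. By Lemma~\ref{lem-loops},
every nonempty open subset of $X$ contains a loop that is not contractible in $X$. So
no such subset is a manifold. By Theorem~\ref{thm-MZ}, no homogeneous metric space is
homeomorphic to $X$.
\end{proof}

\begin{prop}\label{prop-QI}
In the planar case, $X$ is not quasi-isometric to any homogeneous metric space.
\end{prop}

\begin{proof}
Fix $o\in X$ and a nonprincipal ultrafilter. Let $(Y,o_\infty)$ be the asymptotic cone
of $X$, that is, the ultralimit of the pointed spaces $(X,d/n,o)$. It is complete,
geodesic and doubling, and hence proper.

Given $s>0$, choose $k_n$ with $r_{k_n}\le sn<br_{k_n}$, and let $\gamma_n$ and $F_n$
be given by Lemma~\ref{lem-loops} for $o$ and $k_n$. With respect to $d/n$, the loop
$\gamma_n$ is $2s$-Lipschitz and lies within distance $5s$ of $o$, and $F_n$ is
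$(2b/s)$-Lipschitz. Their ultralimits are a loop $\gamma$ within distance $5s$ of
$o_\infty$ and a continuous map $F:Y\to\R/\Z$. The maps $F_n\circ\gamma_n$ are
$4$-Lipschitz, so they converge uniformly to $F\circ\gamma$ along the ultrafilter.
Thus $F\circ\gamma$ has degree $\pm1$, and $\gamma$ is not contractible in $Y$. As $s$
is arbitrary, $Y$ is not a manifold.

Suppose that a homogeneous metric space $(Z,d_Z)$ is quasi-isometric to $X$. Fix
$z\in Z$, and let $Y'$ be the ultralimit of $(Z,d_Z/n,z)$. Then $Y'$ is bi-Lipschitz
homeomorphic to $Y$. It is also homogeneous: if $(z_n)$ represents a point of $Y'$,
then isometries of $Z$ that take $z$ to $z_n$ induce an isometry of $Y'$ that takes
the base point to this point. By Theorem~\ref{thm-MZ}, $Y'$ is a manifold. Then so is
$Y$, a contradiction.
\end{proof}

\subsection{Passing to graphs}

For $s>0$ choose a maximal $s$-separated subset of $X$, and join two of its points by
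an edge if their distance is at most $3s$. Call this graph $G(s)$, and denote its
metric by $d_G$. Since $X$ is geodesic,
\begin{equation}\label{eq-net}
\frac{d(u,v)}{3s}\le d_G(u,v)\le\frac{d(u,v)}s+1
\end{equation}
for all vertices $u,v$. By Theorem~\ref{thm-measure}, the degrees of $G(s)$ are
bounded in terms of $m$ and $b$.

Given vertices $u$ and $v$, take the map of Theorem~\ref{thm-homog} that sends $u$ to
$v$, and compose it with a nearest-point map from $X$ to $G(s)$. By~\eqref{eq-net},
the result is a $C$-quasi-isometry of $G(s)$ that sends $u$ to $v$, with $C=C(m,b)$.
So all the graphs $G(s)$ are $C$-roughly transitive.

\begin{proof}[Proof of Theorem~\ref{thm-graph}]
Take the planar case with the scales of Lemma~\ref{lem-scales}, and let $G=G(1)$. We
have just proved (a). The balls of radius $\frac12$ around the vertices are disjoint,
those of radius $1$ cover $X$, and all of them have measure comparable to $1$. Hence
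(b) follows from~\eqref{eq-growth} and~\eqref{eq-net}. Since $G$ is quasi-isometric to
$X$, part (c) follows from Proposition~\ref{prop-QI}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-finite}]
Take the toral case with the scales of Remark~\ref{rem-alpha}, and let $G_n=G(1/n)$.
Then $\diam G_n\simeq n$ by~\eqref{eq-net}, and $\#G_n\simeq n^\alpha$ by Ahlfors
regularity. By~\eqref{eq-net}, every subsequential limit of the rescaled graphs is
bi-Lipschitz homeomorphic to $X$, which is not a manifold.
\end{proof}

\end{document}
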